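\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ini}{{\rm in}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\K}{\mathcal K}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.-}}

\begin{document}

\title{Generic Blow-up for Inelastic Maxwell Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a plane-symmetric gas of inelastic Maxwell molecules started near a spatially homogeneous state generically blows up in finite time. For every restitution coefficient $0<e<1$ and every size of the periodic box, the data whose density becomes unbounded form an open and dense subset of a neighborhood of that state. In particular, the homogeneous cooling state is destroyed by arbitrarily small inhomogeneous perturbations. In the whole space we also prove almost sure blow-up for small random perturbations without symmetry.
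\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the stability of homogeneous cooling, and the formation of singularities, for the Boltzmann equation of inelastic Maxwell molecules \cite{BCG,BK},
\begin{equation}\label{BE}
\p_t f+v\cdot\nabla_x f=Q(f,f),\qquad Q(f,g)=Q^+(f,g)-f\int_{\R^3}g\,dv .
\end{equation}
The unknown $f(t,x,v)\ge0$ is the density of grains at position $x\in\R^3$ with velocity $v\in\R^3$. The gain term acts on $v$ only. It is given, for any test function $\varphi$, by
\[
(\varphi,Q^+(f,g))=\frac1{4\pi}\int_{\R^3}\int_{\R^3}\int_{S^2}f(v)\,g(w)\,\varphi(v')\,d\sigma\,dv\,dw,
\]
where
\[
v'=\frac{v+w}2+\frac{1-e}4(v-w)+\frac{1+e}4|v-w|\sigma
\]
and $0<e<1$ is the restitution coefficient. Collisions conserve mass and momentum. They cool a homogeneous gas of unit density at the rate $\zeta=(1-e^2)/4$.

The homogeneous equation is very stable. After rescaling, its solutions converge to a self-similar profile, the homogeneous cooling state \cite{BC,BCT}. Bolley and Carrillo \cite{BoCa} proved that the flow contracts the Euclidean Wasserstein distance, and that finite energy suffices for this convergence. For convergence in strong norms see \cite{CCC}. These works put a power of the temperature in front of $Q$. In the homogeneous case this is only a change of time, and here we take the factor to be constant.

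A real granular gas does not stay homogeneous. It forms dense clusters \cite{GZ}, and simulations suggest that their formation follows the Burgers equation \cite{BCDR,ELM}. Density blow-up is known for the equations of granular hydrodynamics \cite{FMAL,Ro}. For inelastic Boltzmann equations, global solutions have been constructed for small mass \cite{BP}, near vacuum \cite{Al}, and near homogeneous states which are heated or nearly elastic \cite{Tr,ALT}. A one-dimensional hydrodynamic limit is obtained in \cite{JR}. The Cauchy problem and the onset of clustering are among the main problems of the subject, see the reviews \cite{Vi,CHMR}. For the related equation of Vlasov type, the blow-up question is raised in \cite{AC} and studied in \cite{CSWX}, numerically and through solutions of infinite mass. For elastic collisions, singular solutions have recently been built from imploding Euler flows, with kernels harder than hard spheres \cite{Bed,JSWZZ}. These are special solutions, far from equilibrium.

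It is thus natural to ask whether anything of the homogeneous stability theory survives a small spatial perturbation. We show that for \eqref{BE} the answer is negative in a strong sense. Near every homogeneous state, the plane-symmetric data whose density blows up in finite time form an \emph{open and dense} set. Moreover, any global solution in this neighborhood can be made to blow up before time $C/\la$ by a perturbation of size $\la$. This is Theorem \ref{main}. It requires neither strong inelasticity nor a large box. We know of no earlier result of generic blow-up, or of blow-up from arbitrarily small perturbations of a homogeneous state, for a Boltzmann equation.

The mechanism is explained in Section \ref{sec-crit}. In plane geometry, let $V(t)$ be the volume occupied by a material layer, with a smooth cutoff in the mass variable. For Maxwell molecules the stress which resists its compression is bounded by the dissipation of the kinetic energy $E$, so that
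\[
\Big|\frac{d^2V}{dt^2}\Big|\le -C\,\frac{dE}{dt}\,.
\]
A layer which is compressed at a speed greater than $CE$ can therefore never be stopped. This estimate is related to Bony's functional \cite{Bo}, used for granular gases in \cite{BP,JR}, and to the first integral of \cite{AC}.

A small perturbation does not meet this criterion. One has to wait until the gas has cooled, and show that a bulk motion is still there. In the meantime the solution concentrates in velocity, and it need not stay close in $L^1$ to any homogeneous solution. In Section \ref{sec-gen} we control, for all times, every solution near a homogeneous state which never meets the criterion, together with its neighbors in a shrinking range. This rests on an estimate for homogeneous cooling under a small source, proved in the appendix. Finally, in Section \ref{sec-rand} we obtain almost sure blow-up in the whole space for random data without symmetry.

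Our arguments use the constant collision kernel in an essential way. They do not apply to hard spheres, nor to a collision frequency proportional to the square root of the local temperature. We do not prove genericity among all three-dimensional periodic data, and we do not describe the profile of the singularity.

\section{A collapse criterion in plane geometry}\label{sec-crit}

We first collect the facts on the collision operator and on local solutions that will be needed. For a function $h$ of $v$ we write
\[
|h|_p=\int|v|^p|h|\,dv,\qquad \rho_h=\int h\,dv,\qquad j_h=\int v\,h\,dv,\qquad \hat h(\xi)=\int {\rm e}^{-i\xi\cdot v}h\,dv .
\]
With $\jv^2=1+|v|^2$, let $Y$ be the space of $h$ for which the two norms $\|\jv^4h\|_{L^1}$ and $\|\jv^{7/2}h\|_{L^\infty}$ are finite. Note that $Y\subset L^2$.

Let $a=(1+e)/2$, and let $\E$ denote the average over $\sigma\in S^2$. If $n$ is a unit vector, then $y=(1-n\cdot\sigma)/2$ is uniformly distributed on $[0,1]$. Set
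\[
L=\big(1-a(2-a)y\big)^{1/2}\in[1-a,1],\qquad R=a\,y^{1/2}.
\]
When $n$ is the direction of $v-w$, we have $|v'-w|=L|v-w|$ and $|v'-v|=R|v-w|$. In particular $L+R>1$ almost surely. The function $\nu(p)=1-\E[L^p+R^p]$ is concave, with
\[
\nu(2)=\zeta,\qquad \nu(4)-2\zeta=\tfrac13a^2\big(1-2(1-a)^2\big)>0 .
\]
The last inequality is the one used in the appendix of \cite{BoCa}. It follows that $\nu(p)>p\zeta/2$ for $p=3,4$.

\begin{lemma}\label{gain}
The operator $Q^+$ has the following properties, with constants depending only on $e$.
\begin{enumerate}
\item[i)] {\bf Fourier transform:} Let $\xi^-=\frac a2(\xi-|\xi|\sigma)$ and $\xi^+=\xi-\xi^-$, so that $|\xi^+|=L|\xi|$ and $|\xi^-|=R|\xi|$. Then $\widehat{Q^+(f,g)}(\xi)=\E[\hat f(\xi^+)\hat g(\xi^-)]$. For $\phi=\phi(y)\ge0$,
\[
\big\|\E[\phi\,|H(\xi^+)|]\big\|_{L^2}\le\E[\phi L^{-3/2}]\,\|H\|_{L^2},
\]
and likewise with $\xi^-$ and $R$. Both $L^{-3/2}$ and $R^{-3/2}$ have finite mean.
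\item[ii)] {\bf Energy:} $\int|v|^2Q(f,f)\,dv=-\zeta\big(\rho_f|f|_2-|j_f|^2\big)$ for $f\ge0$.
\item[iii)] {\bf Higher moments:} For $p=3,4$, $f\ge0$ and any $h$,
\begin{gather*}
\int|v|^pQ(f,f)\,dv\le-\frac{p\zeta}2\rho_f|f|_p+C|f|_{p/2}^2,\\
|Q^+(h,f)|_p+|Q^+(f,h)|_p\le\Big(1-\frac{p\zeta}2\Big)\rho_f|h|_p+C|f|_p|h|_0 .
\end{gather*}
\item[iv)] {\bf Boundedness:} For each of the two norms defining $Y$,
\[
\|Q^+(f,g)\|\le C\big(\|f\|\,|g|_0+|f|_0\,\|g\|\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The formula in i) is Bobylev's identity, and ii) is the usual energy balance; see \cite{BCG}. For fixed $y$, the direction of $\xi^\pm$ is uniform on a circle at a fixed angle from $\xi$. Averaging over such circles is a symmetric Markov operator on $S^2$. The $L^2$ bounds follow by scaling and Minkowski's inequality.

The function $\E|v'|^p$ is continuous and $p$-homogeneous in $(v,w)$. It equals $\E[L^p]|v|^p$ at $w=0$ and $\E[R^p]|w|^p$ at $v=0$. Hence, for every $\eps>0$,
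\[
\E|v'|^p\le(\E[L^p]+\eps)|v|^p+(\E[R^p]+\eps)|w|^p+C_\eps|v|^{p/2}|w|^{p/2}.
\]
Since $\nu(p)>p\zeta/2$, this and Young's inequality give iii).

The $L^1$ bound in iv) follows from $|v'|\le|v|+2|w|$. By the symmetry of circular averages,
\[
Q^+(f,g)(v')=\int g(w)\,\E[L^{-3}f(v)]\,dw=\int f(v)\,\E[R^{-3}g(w)]\,dv .
\]
Here $v$, respectively $w$, is a random point with $|v-w|=|v'-w|/L$, respectively $|v-w|=|v'-v|/R$. We use the first formula if $|v'|\le1$, and also for the part of $f$ on $\{|v|\ge|v'|/4\}$. For the remaining part we use the second one. There $|w|\ge|v'|/(2R)$, and $R^{-3}R^{7/2}\le1$. This gives the weighted $L^\infty$ bound.
\end{proof}

For an integer $s\ge1$, let $X^s$ be the Banach space of functions $f(x,v)$ such that $v\mapsto\|f(\cdot,v)\|_{C^s_b(\R^3)}$ belongs to $Y$. Solutions of \eqref{BE} are understood in Duhamel's form along the free characteristics. We write $\rho(t,x)$ for their density.

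\begin{proposition}\label{local}
Each $0\le f_\ini\in X^s$ has a unique maximal solution $f\ge0$, locally bounded in $X^s$ on an interval $[0,T^*)$. For $T<T^*$, all nearby data have solutions on $[0,T]$, which depend smoothly on the datum. If $T^*<\infty$, then
\[
\int_0^{T^*}\|\rho(t)\|_{L^\infty}\,dt=\infty .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{gain} iv), $Q$ is a bounded bilinear map on $X^s$, and free transport is an isometry of $X^s$. Existence, uniqueness and smooth dependence follow by Picard iteration and the implicit function theorem. Positivity is obtained by putting the loss term into an integrating factor.

Suppose that $T^*$ and the integral are both finite. Then iv), applied at each $x$, and Gronwall's lemma bound $\sup_{x,v}\jv^{7/2}f$. Hence $\sup_xf$ is bounded in $L^1(dv)$, and then in $Y$ by iv) again. The derivatives in $x$ solve linear equations and are bounded in turn. So $f$ extends beyond $T^*$, a contradiction.
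\end{proof}

We say that $f$ \emph{blows up} if $T^*<\infty$. We call $f$ \emph{planar} if it depends on the position only through $x_1\in\T=\R/\mathbb Z$, which is then denoted by $x$. For planar $f\not\equiv0$ we set
\[
j=\int v_1f\,dv,\qquad M=\int_\T\rho\,dx,\qquad E=\int_\T|f|_2\,dx,\qquad \mu(x)=\frac1M\int_0^x\rho .
\]
For $\chi\in C^2(\T)$ we define
\begin{equation}\label{Delta}
\Delta_\chi(f)=\frac1M\Big|\int_\T\chi'(\mu)\,j\,dx\Big|-\frac{\|\chi''\|_{L^\infty}E}{\zeta M^2}\,.
\end{equation}
We call $f$ \emph{collapsing} if $\Delta_\chi(f)>0$ for some $\chi$. This condition is open for the norm of $L^1(\jv^2dx\,dv)$.

\begin{proposition}\label{crit}
If a planar solution satisfies $\Delta_\chi(f(t_0))>0$, then
\[
T^*\le t_0+\frac{2\|\chi\|_{L^\infty}}{\Delta_\chi(f(t_0))}\,.
\]
\end{proposition}

\begin{proof}
Let $\Pi=\int v_1^2f\,dv$, so that $\p_t\rho+\p_xj=0$ and $\p_tj+\p_x\Pi=0$. Extend $\mu$ from time $t_0$ by $\p_t\mu=-j/M$. Then $\p_x\mu=\rho/M$ at all times. The function $V(t)=\int_\T\chi(\mu)\,dx$ satisfies
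\[
V'=-\frac1M\int_\T\chi'(\mu)\,j\,dx,\qquad V''=-\frac1{M^2}\int_\T\chi''(\mu)\,(\rho\Pi-j^2)\,dx .
\]
On the other hand,
\[
0\le\rho\Pi-j^2=\frac12\iint(v_1-w_1)^2f(v)f(w)\,dv\,dw\le\rho|f|_2-|j_f|^2 .
\]
By Lemma \ref{gain} ii), the integral in $x$ of the last term is $-E'/\zeta$. Therefore
\begin{equation}\label{key}
|V'(t)-V'(t_0)|\le\frac{\|\chi''\|_{L^\infty}E(t_0)}{\zeta M^2}\qquad\text{for }t_0\le t<T^*.
\end{equation}
So $V'$ keeps its sign and $|V'|\ge\Delta_\chi(f(t_0))$. Since $|V|\le\|\chi\|_{L^\infty}$, the claim follows.
\end{proof}

As a first consequence, a dense gas blows up essentially no later than the Burgers flow of its initial velocity.

\begin{corollary}
Let $0\le f_\ini\in X^1$ be planar, with $\rho>0$ and with non-constant velocity $u=j/\rho$. Then
\[
\limsup_{K\to\infty}T^*(Kf_\ini)\le\frac1{\max(-\p_xu)}\,.
\]
\end{corollary}

\begin{proof}
For $\chi\ge0$, both $V(0)=\int\chi(\mu)\,dx$ and $V'(0)=\int\chi(\mu)\,\p_xu\,dx$ are independent of $K$. By \eqref{key}, $0\le V(t)\le V(0)+t\,(V'(0)+O(1/K))$. Let $K\to\infty$, and then concentrate $\chi\circ\mu$ at a minimum point of $\p_xu$.
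\end{proof}

\section{Generic blow-up near homogeneous states}\label{sec-gen}

Let $\mathcal X^s$ be the cone of \emph{plane-symmetric} data. These are the planar $0\le f\in X^s$ which are invariant under $(v_2,v_3)\mapsto(-v_2,-v_3)$ and satisfy $\int_\T j\,dx=0$. The last condition only fixes the Galilean frame. The cone is preserved by \eqref{BE}, and on it $j_f=(j,0,0)$.

\begin{theorem}\label{main}
For each $0<e<1$ there is an integer $s$ with the following property. Let $G_\ini\in\mathcal X^s$ be independent of $x$ and of unit mass. Then there are a neighborhood $\mathcal V$ of $G_\ini$ in $\mathcal X^s$, a function $h_\ini\in\mathcal X^s$ and constants $\la_0,C>0$ such that:
\begin{enumerate}
\item[i)] The set $\mathcal B$ of data in $\mathcal V$ which blow up is open and dense in $\mathcal V$.
\item[ii)] If $f_\ini\in\mathcal V\setminus\mathcal B$, for instance if $f_\ini=G_\ini$, then
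\[
T^*(f_\ini+\la h_\ini)\le C/\la\qquad\text{for all }0<\la\le\la_0 .
\]
\item[iii)] If $f_\ini\in\mathcal V\setminus\mathcal B$, then $E(t)$ decays exponentially and $\rho(t)$ converges uniformly as $t\to\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
\
\begin{enumerate}
\item The period, the mean density and a constant factor in front of $Q$ can all be normalized to $1$ by rescaling $f,t,x,v$. Since $G_\ini$ is arbitrary, the theorem holds in every box and at every density.
\item One may take for $G_\ini$ the homogeneous cooling state. It has a finite fourth moment \cite{BoCa} and an exponentially decaying Fourier transform \cite[Theorem 5.3]{BC}, so it belongs to $Y$ by interpolation.
\item The function $h_\ini$ is a trigonometric polynomial of degree one in $x$.
\end{enumerate}
\end{remark}

In the rest of this section $G(t)$ is the homogeneous solution with datum $G_\ini$. Its thermal speed is proportional to
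\[
\ell=\ell(t)={\rm e}^{-\zeta t/2}.
\]
Indeed, Lemma \ref{gain} gives $|G|_2=\ell^2|G_\ini|_2$ and $|G|_4\le C(1+t)\ell^4$.

\subsection{Cooling under a small source}

At a fixed position, we regard \eqref{BE} as the homogeneous equation with source $-v_1\p_xf$. Functions of $v$ will be measured at the thermal scale by
\[
[h]_t=|h|_0+\ell(t)^{-3}|h|_3 ,
\]
so that $|h|_p\le\ell^p[h]_t$ for $0\le p\le3$. The next statement says that, up to an arbitrarily small loss, a linear perturbation is controlled in this strong norm by its mass, its momentum and its source. All functions in it are continuous in time with values in $L^1(\jv^3dv)$.

\begin{proposition}\label{cool}
Given $G_\ini$ and $0<\delta\le1$, there are $\eps,C>0$ such that the following holds for all $0\le t_0\le T$. Let $f(t,v)\ge0$ solve $\p_tf=Q(f,f)+S$ on $[0,T]$, with
\begin{equation}\label{hyp}
[f(0)-G_\ini]_0\le\eps,\qquad|\rho_f-1|\le\eps,\qquad|j_f|\le\eps\ell^{5/4},\qquad[S]_t\le\eps\ell^{1/2}.
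\end{equation}
Let $h$, possibly complex, solve $\p_th=Q(h,f)+Q(f,h)+S_h$ on $[t_0,T]$. Then
\[
[h(T)]_T\le C\,\ell(T)^{-\delta}\,\K,\qquad \K=[h(t_0)]_{t_0}+\sup_{t_0\le t\le T}\Big(|\rho_h|+\frac{|j_h|}\ell+[S_h]_t\Big).
\]
\end{proposition}

The proof is postponed to the appendix.

\subsection{Solutions which are never collapsing}

We shall test the criterion against the velocity itself. Let $f\in\mathcal X^s$ with $1/2\le\rho\le2$, and let $u=j/\rho$. Since $\int u\,d\mu=0$, the relations $\chi'(\mu)=u$ and $\chi(0)=0$ define a function $\chi\in C^2(\T)$. It satisfies
\begin{equation}\label{test}
\|\chi\|_{L^\infty}\le2\|j\|_{L^2},\qquad\Delta_\chi(f)\ge\frac14\|j\|_{L^2}^2-\frac4\zeta\,E\,\|\p_xu\|_{L^\infty}.
\end{equation}

We also use the Landau--Kolmogorov inequality. If $g$ is a $C^n$ function on $\R$ or on $\R\times[0,1]$ with values in a Banach space, then
\begin{equation}\label{LK}
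\sup\|\nabla^mg\|\le C\big(\sup\|g\|\big)^{1-m/n}\Big(\sum_{i\le n}\sup\|\nabla^ig\|\Big)^{m/n},\qquad0\le m\le n .
\end{equation}
The vector-valued case follows from the scalar one by duality. Applied to the translates of a function of $x\in\T$, it gives the same inequality with $L^1(\T)$ norms in $x$.

Let $\kappa>0$ be a small absolute constant. The notation $\ell^{b-}$ stands for $\ell^{b-c\kappa}$, where $c$ is an absolute constant. Only finitely many values of $c$ occur, and $\kappa$ is fixed so that $c\kappa\le1/20$ for all of them.

\begin{proposition}\label{boot}
There is $s=s(e)$, and for each $G_\ini$ there are $\eta,C>0$, such that the following holds. Let $f_\ini,h_\ini\in\mathcal X^s$ satisfy $\|f_\ini-G_\ini\|_{X^s}\le\eta$ and $\|h_\ini\|_{X^s}\le\eta$. Let $f_\la$ be the solution with datum $f_\ini+\la h_\ini$. Assume that $f_0(t)$ is not collapsing for any $t<T^*(f_\ini)$. Then, for all $t\ge0$ and all
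\[
\la\in I(t)=[0,\ell(t)^{3/2}],
\]
the solution $f_\la$ exists at time $t$ and satisfies
\begin{equation}\label{concl}
|\rho-1|\le\kappa,\quad|\p_x\rho|\le C,\quad E\le C\ell^{2-},\quad\|j\|_{C^1}\le C\ell^{\frac32-},\quad|\p_t\p_\la j|\le C\ell^{\frac12-}.
\end{equation}
\end{proposition}

\begin{proof}
We treat $\la$ as a second space variable. As is customary in instability problems (see for instance \cite{Gr}), we combine a crude bound on many derivatives with sharp bounds on a few. Let $D=(\p_x,\ell^{3/2}\p_\la)$ and
\[
N(t)=\sum_{|\alpha|\le s}\ \sup_{\la\in I(t)}\iint\jv^4|D^\alpha f_\la|\,dx\,dv,\qquad B=2+2\sup_t\int\jv^4G(t)\,dv .
\]
The integer $s\ge1/\kappa$ is fixed in Step 4. The intervals $I(t)$ decrease. So if $\la\in I(t)$, the bounds obtained at earlier times apply to $f_\la$.

Assume that for $t\le T$ and $\la\in I(t)$ the solutions exist and
\begin{equation}\label{H}
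|\rho-1|\le\kappa,\qquad|j|\le\ell^{4/3},\qquad N\le B\ell^{-\kappa s}.
\end{equation}
We shall prove \eqref{concl} and improve \eqref{H} strictly. By Proposition \ref{local} and continuity, this proves the statement.

We choose first a large time $t_1$, and then $\eta$. The constants $C$ are independent of $t_1$, $\eta$ and $T$. As $\eta\to0$, the functions $f_\la-G$ and $D^\alpha f_\la$, $1\le|\alpha|\le s$, tend to zero in $L^1(\jv^4dv;C(\T))$, uniformly for $t\le t_1$ and $\la\le1$. Hence \eqref{H} holds strictly on $[0,t_1]$, and $N(t_1)\le B$.

\step{1} \emph{Moments.} Lemma \ref{gain} ii) gives $E'\le-\zeta(1-\kappa)E+\zeta\ell^{8/3}$, so $E\le C\ell^{2-}$. We apply \eqref{LK} in the variables $(x,\ell^{-3/2}\la)$. For $0\le p\le4$ and $|\alpha|\le3$, it gives
\[
\sup_\la\int_\T|D^\alpha f|_p\,dx\le C\,\ell^{-3\kappa}\Big(\sup_\la\int_\T|f|_p\,dx\Big)^{1-|\alpha|/s}.
\]
With $p=2$ and the embedding $W^{1,1}(\T)\subset L^\infty(\T)$, we get $|f|_2\le C\ell^{2-}$ at every $x$. Then Lemma \ref{gain} iii) gives
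\[
\frac d{dt}\int_\T|f|_4\,dx\le-2\zeta(1-\kappa)\int_\T|f|_4\,dx+C\ell^{4-}.
\]
So $\int|f|_p\,dx\le C\ell^{p-}$ for $p=4$, and by H\"older's inequality for all $0\le p\le4$. Interpolating again, we find at every $(x,\la)$
\begin{equation}\label{mom}
|D^\alpha f|_p\le C\ell^{p-}\qquad\text{for }|\alpha|\le2,\ 0\le p\le4 .
\end{equation}

\step{2} \emph{Bulk motion.} By \eqref{mom}, $|\p_xu|\le C\ell^{1-}$. Since $f_0$ is not collapsing, \eqref{test} gives $\|j_0\|_{L^2}\le C\ell^{\frac32-}$. Interpolation with the bound on $N$ gives $|j_0|\le C\ell^{\frac32-}$.

For all $\la\in I(t)$, \eqref{mom} also yields
\[
|\p_t\p_\la j|\le|\p_x\p_\la f|_2\le C\ell^{-3/2}\ell^{2-}=C\ell^{\frac12-}.
\]
This is integrable in time, so $|\p_\la j|\le C$ and $|j_\la|\le|j_0|+C\la\le C\ell^{\frac32-}$. One more interpolation gives $\|j_\la\|_{C^1}\le C\ell^{\frac32-}$. Finally, from $\p_t\rho=-\p_xj$ and \eqref{mom},
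\[
|\rho(t)-\rho(t_1)|\le C\ell(t_1)\ \text{ for }t\ge t_1,\qquad|\p_x\rho|\le C,\qquad|\p_\la\rho|\le C\ell^{-1}.
\]
This proves \eqref{concl}. It also improves the first two bounds in \eqref{H}, if $t_1$ is large and $\eta$ is small.

\step{3} \emph{First derivatives.} Let $\eps$ be given by Proposition \ref{cool} for $\delta=\kappa/4$. Fix $(x,\la)$ and put $S=-v_1\p_xf$. By \eqref{mom}, $[S]_t\le C\ell^{1-}$. Hence \eqref{hyp} holds for $t\ge t_1$ if $t_1$ is large, and for $t\le t_1$ if $\eta$ is small.

The functions $h=\p_xf$ and $h=\p_\la f$ solve the linearized equation with $S_h=-v_1\p_xh$. By \eqref{mom} and Step 2, on $[0,t]$ we have $\K\le C$ for the first and $\K\le C\ell(t)^{-1}$ for the second. Set
\[
A_n=\sum_{1\le|\alpha|\le n}\ \sup_{x,\ \la\in I(t)}\int\jv^4|D^\alpha f|\,dv .
\]
Proposition \ref{cool}, together with \eqref{mom} for $p=4$, gives
\begin{equation}\label{A1}
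A_1\le C\ell^{-\kappa/4}.
\end{equation}

\step{4} \emph{Higher derivatives.} Take $t_1$ so large that $\int\jv^4f\,dv\le3$ for $t\ge t_1$. We differentiate \eqref{BE} and use the $L^1$ bound of Lemma \ref{gain} iv). Transport preserves the norm of $L^1(\jv^4dx\,dv)$, and the weight $\ell^{3/2}$ decreases. The terms in which all derivatives fall on one factor contribute at most $C_0N$, where $C_0$ depends only on $e$.

In each other term, one factor carries $n$ derivatives with $1\le n\le s/2$, and the other carries between $1$ and $s-n$. We bound the first factor in $L^\infty(dx)$ and the second in $L^1(dx)$. Since $A_{s-1}\le CN$, we may apply \eqref{LK} to $Df$ in both norms. By \eqref{H} and \eqref{A1}, the term is at most
\[
C\big(\ell^{-\kappa/4}\big)^{2-\vartheta}\big(\ell^{-\kappa s}\big)^{\vartheta},\qquad\vartheta=\frac{n-1}{s-2}+\frac{s-n-1}{s-1}\le1-\frac1{2(s-1)}\,.
\]
As $\frac12+(s-\frac14)\vartheta\le s-\frac14$, we obtain
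\[
N(t)\le B+\int_{t_1}^t\Big(C_0N+C\ell^{-\kappa(s-1/4)}\Big)\,dt'.
\]
Now fix $s$ so that $\kappa\zeta(s-1)/2\ge C_0$. Gronwall's lemma gives $N\le C\ell^{-\kappa(s-1/4)}$ for $t\ge t_1$. If $t_1$ is large, this is smaller than $B\ell^{-\kappa s}$.
\end{proof}

\subsection{Persistence of the bulk motion}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
\

\step{1} \emph{A linear mode which is not damped.} The function ${\rm e}^{2\pi ix}k(t,v)$ solves the linearization of \eqref{BE} at $G$ if
\begin{equation}\label{mode}
\p_tk+2\pi iv_1k=Q(k,G)+Q(G,k).
\end{equation}
By Lemma \ref{gain} iv), this equation can be solved in $Y$ both forward and backward in time. Fix a real $\phi\in C_c^\infty$, even in $(v_2,v_3)$, with $\int\phi=0$ and $\int v_1\phi=1$. For a large time $t_0$, put $\ell_0=\ell(t_0)$ and let $k$ be the solution on $[0,\infty)$ with
\[
k(t_0,v)=\ell_0^{-4}\phi(v/\ell_0).
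\]
We identify $j_k$ with its first component, the others being zero. Thus $j_k(t_0)=1$, $[k(t_0)]_{t_0}\le C/\ell_0$ and $|k(t_0)|_4\le C\ell_0^3$.

For $T>t_0$ let $K=\sup_{[t_0,T]}\ell^{3/2}[k]_t$. On $[t_0,T]$ we have $|j_k'|\le2\pi|k|_2\le CK\ell^{1/2}$. Hence $|j_k|\le C(1+K)$ and $|\rho_k|\le C(1+K)(1+t)$. By Lemma \ref{gain} iii),
\[
\frac d{dt}|k|_4\le-2\zeta|k|_4+C|G|_4|k|_0\le-2\zeta|k|_4+CK\ell^2,
\]
so $|k|_4\le C(1+K)\ell^2$. The source $S_k=-2\pi iv_1k$ therefore satisfies $[S_k]_t\le C(1+K)\ell^{-1}$.

Proposition \ref{cool} with $f=G$ and $\delta=1/4$ now gives $[k]_t\le C(1+K)\ell^{-5/4}$. That is, $K\le C\ell_0^{1/4}(1+K)$, with $C$ independent of $t_0$ and $T$. For large $t_0$ we get $K\le1$. Then $j_k(t)$ has a limit $j_\infty$ with $|j_\infty-1|\le C\ell_0^{1/2}$. We fix $t_0$ so that $j_\infty\ne0$, and set
\[
h_\ini(x,v)=c\,\Big({\rm Re}\big({\rm e}^{2\pi ix}k(0,v)\big)+|k(0,v)|+k_0(v)\Big).
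\]
Here $0\le k_0\in C_c^\infty$ is even in $(v_2,v_3)$ and makes the total momentum vanish. The constant $c>0$ is such that $\|h_\ini\|_{X^s}\le\eta$, with $\eta$ from Proposition \ref{boot}. Then $h_\ini\in\mathcal X^s$.

\step{2} \emph{Proof of} ii). Let $f_\ini$ be $\eta$-close to $G_\ini$, with a global solution. By Proposition \ref{crit} this solution is never collapsing, so Proposition \ref{boot} applies. Define
\[
\Gamma(t,\la)=\int_\T{\rm e}^{-2\pi ix}\,\p_\la j_\la(t,x)\,dx,\qquad z=\frac c2\,j_\infty\ne0 .
\]
If $f_\ini=G_\ini$, then $\Gamma(t,0)=\frac c2j_k(t)$, which tends to $z$. In general, \eqref{concl} gives
\[
|\Gamma(t,\la)-\Gamma(t_2,\la)|\le C\ell(t_2)^{1/4}\qquad\text{for }t\ge t_2,\ \la\in I(t).
\]
Choose $t_2$ large. Then choose a small open neighborhood $\mathcal V$ and a small $\la_0$, using smooth dependence on $[0,t_2]$. We obtain
\[
|\Gamma(t,\la)-z|\le|z|/2\qquad\text{for }t\ge t_2,\ \la\in I(t),\ \la\le\la_0 .
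\]

Given $0<\la\le\la_0$, let $t_\la$ be the time at which $\ell^{3/2}=\la$. We may assume $t_\la\ge t_2$. Integrating $\Gamma$ over $[0,\la]$, we find $\|j_\la-j_0\|_{L^2}\ge|z|\la/2$ at time $t_\la$. By \eqref{concl}, both $f_0$ and $f_\la$ satisfy at that time
\[
E\,\|\p_xu\|_{L^\infty}\le C\ell^{\frac72-}=o(\la^2),
\]
uniformly in $f_\ini$. Since $f_0$ is not collapsing, \eqref{test} gives $\|j_0\|_{L^2}=o(\la)$. After decreasing $\la_0$, we thus have $\|j_\la\|_{L^2}\ge|z|\la/4$. Applying \eqref{test} to $f_\la$ gives $\Delta_\chi(f_\la(t_\la))\ge\|j_\la\|_{L^2}^2/8$. By Proposition \ref{crit},
\[
T^*(f_\ini+\la h_\ini)\le t_\la+\frac{32}{\|j_\la(t_\la)\|_{L^2}}\le\frac C\la\,.
\]

\step{3} \emph{Proof of} i) \emph{and} iii). By Propositions \ref{crit} and \ref{boot}, a datum in $\mathcal V$ belongs to $\mathcal B$ if and only if its solution is collapsing at some time. This condition is open by continuous dependence, so $\mathcal B$ is open. It is dense by ii). Finally, iii) follows from \eqref{concl} and $\p_t\rho=-\p_xj$.
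\end{proof}

\section{Random data without symmetry}\label{sec-rand}

In this last section we consider a gas which fills $\R^3$ and is statistically homogeneous. No symmetry is needed in this setting, because a random datum contains arbitrarily large planar patches.

Let $G_\ini\in Y$ be a probability density with zero mean. Let $0\le k\in Y$ satisfy $\int v_1k\,dv\ne0$; it may be arbitrarily small. Take $0\le\psi\in C_c^\infty(\R)$ with $\sum_{n\in\mathbb Z}\psi(\cdot-n)=1$. Let $(\beta_n)_{n\in\mathbb Z^3}$ be independent random variables, equal to $0$ or $1$ with probability $1/2$, and set
\[
f_\ini(x,v)=G_\ini(v)+k(v)\sum_{n\in\mathbb Z^3}\beta_n\prod_{i=1}^3\psi(x_i-n_i).
\]

\begin{theorem}\label{rand}
There is a deterministic $T<\infty$ such that $T^*(f_\ini)\le T$ almost surely. In particular, $\sup_{x\in\R^3}\rho(t,x)$ is almost surely unbounded on $[0,T^*)$.
\end{theorem}

\begin{proof}
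For an integer $m$, consider the choice $\beta_n=1$ exactly when $n_1$ lies in $[0,m)$ modulo $2m$. Let $g$ be the corresponding solution. Then $\tilde g(t,x,v)=2m\,g(2mt,2mx,v)$ is a planar solution. As $m\to\infty$, $\tilde g(0)/(2m)$ converges in $L^1(\jv^2dx\,dv)$ to $G_\ini+{\bf 1}_{(0,1/2)}(x)\,k$. This limit has a non-constant velocity $j/\rho$. So, for a suitable $\chi$, the first term of $\Delta_\chi(\tilde g(0))$ in \eqref{Delta} has a positive limit, while the second is $O(1/m)$. By Proposition \ref{crit}, $g$ blows up for large $m$. Fix such an $m$, and let $T$ be the blow-up time of $g$.

Almost surely, for every $i\ge1$ there is a translate $f_i$ of $f$ whose datum agrees with that of $g$ for $|x|\le i$. Suppose that $T^*(f_\ini)>T$. For $t<T$ put
\[
W(t,v)=\sup_xf+\sup_xg,\qquad d(t,v)=\sup_{r>0}\ \limsup_{i\to\infty}\ \sup_{|x|\le r}|f_i-g| .
\]
Then $d\le W$, and $|W|_0$ is locally bounded on $[0,T)$. For fixed $v$, the characteristics ending in a ball stay in a bounded set. Hence Duhamel's formula and Fatou's lemma give
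\[
d(t)\le\int_0^t\Big(Q^+(d,W)+Q^+(W,d)+d\,|W|_0+W\,|d|_0\Big)\,dt'.
\]
Integrating in $v$ and using Gronwall's lemma, we find $d=0$. So the density of $g$ on $[0,T)$ is bounded by $\sup_{t\le T}\|\rho_f(t)\|_{L^\infty}<\infty$. This contradicts Proposition \ref{local}.
\end{proof}

The supremum in Theorem \ref{rand} is taken over the whole space. We do not claim that the density blows up in a fixed bounded region.

\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\section*{Appendix: Linear perturbations of a cooling gas}

In this appendix we prove Proposition \ref{cool}. The argument uses the Fourier distance of \cite{GTW}, a control of Fourier tails in the spirit of \cite{FPTT}, and a splitting into a regular and a small part as in \cite{MM}.

We write $\rho=\rho_f$, $F=\hat f$ and $H=\hat h$. A superscript $\pm$ means evaluation at $\xi^\pm$. Let $\gamma=\delta/18$, and let $0<\omega\le1-a$ be a small constant depending only on $e$. The other constants depend on $e$, $\delta$ and $G_\ini$. The number $\eps\le\gamma/4$ is chosen last.

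\step{1} \emph{Moments of $f$.} By Lemma \ref{gain} and \eqref{hyp},
\[
\frac d{dt}|f|_2\le-\zeta(1-\eps)|f|_2+C\ell^{5/2},\qquad\frac d{dt}|f|_3\le-\frac{3\zeta}2(1-\eps)|f|_3+C|f|_2^{3/2}+\ell^3 .
\]
Therefore
\begin{equation}\label{a1}
|f|_2\le C\ell^{2-\gamma},\qquad|f|_3\le C\ell^{3-3\gamma/2}.
\end{equation}
Let $q(t)=\min_{|\xi|=1}\int(\xi\cdot v)^2f\,dv$. For $|\xi|=1$, Bobylev's identity gives
\[
\int(\xi\cdot v)^2Q^+(f,f)\,dv=\E\iint(\xi^+\!\cdot v+\xi^-\!\cdot w)^2f(v)f(w)\,dv\,dw\ge(1-\zeta)\rho q-2|j_f|^2 .
\]
So $q'\ge-\zeta(1+\eps)q-C\eps\ell^{5/2}$ almost everywhere. Since $G_\ini$ is a density, $q(0)$ is bounded below for small $\eps$, and hence $q\ge c\,\ell^{2+\gamma}$. Taylor's formula now gives
\[
|F|\le\rho-\tfrac12q|\xi|^2+C|j_f|^2|\xi|^2+|f|_3|\xi|^3\qquad\text{when }|f|_2|\xi|^2\le\rho .
\]
Consequently there are $c_1,c_2>0$ such that
\begin{equation}\label{a2}
|F|/\rho\le1-c_1\ell^{2+\gamma}|\xi|^2\qquad\text{for }|\xi|\le c_2\ell^{-1+3\gamma}.
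\end{equation}

\step{2} \emph{Decay of $F$.} The function $\Phi(r)=\max({\rm e}^{-r},\omega)$ satisfies, for some $c_\omega>0$,
\begin{equation}\label{a3}
\Phi(r)-\E[\Phi(Lr)\Phi(Rr)]\ge c_\omega\min(r,1).
\end{equation}
For $r\le\log(1/\omega)$ this holds because $L+R>1$ almost surely. For larger $r$ the left side is non-decreasing. Fix $A\ge1+20/c_\omega$. For small $b>0$ put
\[
r=b\,\ell^{1+4\gamma}|\xi|,\qquad r_0=\frac{bc_2}A\,\ell^{7\gamma},\qquad\Psi(t,\xi)=\max({\rm e}^{r_0-r},\omega).
\]
We claim that $|F|/\rho<\Psi$ everywhere.

This is clear if $r<r_0$. If $r_0\le r\le Ar_0$, then \eqref{a2} gives $|F|/\rho\le1-c_1c_2^2A^{-2}\ell^{7\gamma}$, whereas $\Psi\ge1-bc_2\ell^{7\gamma}$. So the claim holds there for small $b$. It also holds at $t=0$ for small $b$ and $\eps$, because $\sup_{|\xi|\ge c_2}|\hat G_\ini|<1$ and $\hat G_\ini$ vanishes at infinity.

If the claim fails, there is a first contact point, since $F$ vanishes at infinity locally uniformly in time. At that point $r>Ar_0$. We use $\Phi\le\Psi\le{\rm e}^{r_0}\Phi$ and \eqref{a3}, with $b$ so small that $Ar_0\le1$, and obtain
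\[
\p_t\frac{|F|}\rho\le\rho\big(\E[\Psi^+\Psi^-]-\Psi\big)+4|S|_0\le-\frac12c_\omega Ar_0+6r_0+4\eps\ell^{1/2}\le-3r_0 .
\]
The last inequality holds for small $\eps$, because $7\gamma\le1/2$. But the one-sided time derivatives of $\Psi$ are at least $-r_0$. This contradiction proves the claim.

Thus $|F|\le\omega\rho$ for $|\xi|\ge C\ell^{-1-4\gamma}$. Since $L\ge\omega$, there is an increasing function $\Xi(t)=C\ell^{-1-4\gamma}$, with a larger $C$, such that
\begin{equation}\label{a4}
|F^+|\le\omega\rho,\qquad|F^-|\le\rho\,(\omega+{\bf 1}_{R\le\omega})\qquad\text{for }|\xi|\ge\Xi(t).
\end{equation}
The event $R\le\omega$ has probability at most $4\omega^2$.

\step{3} \emph{Uniform bound on $H$.} We have
\[
\p_tH=\E[H^+F^-+F^+H^-]-\rho H-\rho_hF+\hat S_h .
\]
Let $Z=H-\rho_h+i\xi\cdot j_h$. Since $\xi^++\xi^-=\xi$,
\begin{align*}
\p_tZ={}&\E[Z^+F^-+F^+Z^-]-\rho Z+\rho_h\,\E[F^++F^--F-\rho]\\
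&-i\,\E\big[\xi^+\!\cdot j_h\,(F^--\rho)+\xi^-\!\cdot j_h\,(F^+-\rho)\big]+\big(\hat S_h-\rho_{S_h}+i\xi\cdot j_{S_h}\big).
\end{align*}
The last three terms are bounded by
\[
C|\xi|^2\big(|\rho_h||f|_2+|j_h||f|_1+|S_h|_2\big)\le C\K\ell^{2-\gamma}|\xi|^2 .
\]
As $|F|\le\rho$ and $\E[L^2+R^2]=1-\zeta$, Duhamel's formula and Gronwall's lemma give $|Z|\le C\K\ell^{2-\gamma}|\xi|^2$. Hence $|H|\le C\K\ell^{-9\gamma}$ for $|\xi|\le\Xi(t)$.

Let $\bar H(t)$ be the supremum of $|H|$ over $[t_0,t]\times\R^3$. If $|\xi|\ge\Xi(t)$, then \eqref{a4} holds at $\xi$ on all of $[t_0,t]$. So on that interval
\[
\p_t|H|\le-\rho|H|+\rho(2\omega+4\omega^2)\bar H+C\K .
\]
For small $\omega$, the two ranges of $\xi$ together give
\begin{equation}\label{a5}
\bar H\le C\K\ell^{-9\gamma}.
\end{equation}

\step{4} \emph{Splitting of $f$.} Write $f=f^{\rm r}+f^{\rm s}$, where
\begin{align*}
\p_tf^{\rm s}&=Q^+(f^{\rm s},f^{\rm s})-\rho f^{\rm s}+S,&f^{\rm s}(0)&=f(0)-G_\ini,\\
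\p_tf^{\rm r}&=Q^+(f^{\rm r},f)+Q^+(f^{\rm s},f^{\rm r})-\rho f^{\rm r},&f^{\rm r}(0)&=G_\ini .
\end{align*}
From $\frac d{dt}|f^{\rm s}|_0\le|f^{\rm s}|_0^2-\frac12|f^{\rm s}|_0+\eps$ we get $|f^{\rm s}|_0\le4\eps$. The second equation is linear in $f^{\rm r}$, and bounded on $L^1$ and on $L^2$ by Lemma \ref{gain} i). So $f^{\rm r}\in L^2$. We estimate the Fourier transform of $Q^+(f^{\rm r},f)$ by a constant for $|\xi|\le\Xi$, and by \eqref{a4} for $|\xi|\ge\Xi$. This gives
\[
\frac d{dt}\|f^{\rm r}\|_{L^2}\le\big(-\rho+C_e(\omega+\eps)\big)\|f^{\rm r}\|_{L^2}+C\,\Xi^{3/2},
\]
where $C_e$ depends only on $e$. For small $\omega$ and $\eps$ it follows that
\begin{equation}\label{a6}
\|f^{\rm r}\|_{L^2}\le C\ell^{-3/2-6\gamma}.
\end{equation}

\step{5} \emph{Conclusion.} Let $m=\sup_{[t_0,T]}|h|_0$. By Lemma \ref{gain} iii),
\[
\frac d{dt}|h|_3\le-\frac{3\zeta}2\rho\,|h|_3+C|f|_3\,m+\ell^3\K .
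\]
Together with \eqref{a1}, this gives
\begin{equation}\label{a7}
|h|_3\le C\ell^{3-3\gamma/2}(m+\K).
\end{equation}
We now estimate $Q^+(h,f)+Q^+(f,h)$ in $L^1$, separating the ball of radius $\varrho=\Lambda\ell^{1-\gamma/2}$ from its complement. Outside the ball, Lemma \ref{gain} iii), \eqref{a1} and \eqref{a7} give the bound
\[
C\varrho^{-3}\big(|h|_3+|f|_3\,m\big)\le C\Lambda^{-3}(m+\K).
\]
Inside, the part $f^{\rm s}$ contributes at most $8\eps m$. By the Cauchy--Schwarz inequality, Lemma \ref{gain} i), \eqref{a5} and \eqref{a6}, the part $f^{\rm r}$ contributes at most
\[
C\varrho^{3/2}\bar H\,\|f^{\rm r}\|_{L^2}\le C\Lambda^{3/2}\K\ell^{-16\gamma}.
\]
Hence, for $\Lambda\ge1$,
\[
\frac d{dt}|h|_0\le-\frac12|h|_0+\big(8\eps+C\Lambda^{-3}\big)m+C\Lambda^{3/2}\K\,\ell(T)^{-16\gamma}.
\]
Taking $\Lambda$ large and $\eps$ small, we get $m\le C\K\ell(T)^{-16\gamma}$. With \eqref{a7}, this gives $[h(T)]_T\le C\K\ell(T)^{-18\gamma}$, which proves Proposition \ref{cool}. \qed

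\end{document}
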